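# Blocks for mod $p$ representations of $\mathrm{GL}_2(F)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F\neq\mathbb Q_p$ be a finite extension of $\mathbb Q_p$, with $p$ any prime. We prove that two absolutely irreducible admissible mod $p$ representations of $\mathrm{GL}_2(F)$ lie in the same block if and only if they have the same central character. We also prove that any finite set of them with the same central character embeds in the reduction of one indecomposable admissible unitary completion of a crystalline locally algebraic representation. The locally algebraic representation can be fixed in advance.

## 1. Introduction

Let $F/\mathbb Q_p$ have degree $d$ and residue field $\mathbb F_q$. Let $G=\mathrm{GL}_2(F)$, and let $k$ be an algebraic extension of $\mathbb F_q$. The *extension graph* has as vertices the irreducible admissible smooth $k$-representations of $G$. Two vertices are joined if there is a non-split extension between them, in either order. A *block* is a connected component of this graph.

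### Previous results

For $F=\mathbb Q_p$, Paškūnas [P3, Theorem 1.1] proved that two absolutely irreducible representations with non-zero $\mathrm{Ext}^1$ both occur in the reduction of the universal unitary completion of one crystalline locally algebraic representation. He deduced the list of blocks for every $p$, completing computations of Breuil–Paškūnas, Colmez, Emerton and himself. These blocks have at most four elements. Their structure is now known in much more detail [PT, DEG1, DEG2].

For $F\ne\mathbb Q_p$, the closest results known to me are the following.

* There are no non-split extensions between distinct principal series [BP, Ha]. Some non-split extensions between principal series and supersingular representations occur in the cohomology of Shimura curves [HW].
* For $p>2$, a single absolutely irreducible admissible representation embeds in the reduction of an admissible completion of a locally algebraic representation [P2, Theorem 1.1]. The type must be compatible with its Serre weights, and the Hecke eigenvalue is not controlled.
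* The centre of the category of all smooth representations is known [AS, Do]. The answer has the same form for $F=\mathbb Q_p$, so it does not detect blocks.

To my knowledge, the blocks have not been determined for any $F\neq\mathbb Q_p$.

### New results

**From now on $d\ge2$.** There is no hypothesis on $p$, on ramification or on genericity.

**Theorem A.** *Two absolutely irreducible admissible representations of $G$ lie in the same block if and only if they have the same central character.*

*More precisely, let $\mathcal P$ be a finite set of such representations with the same central character. After a finite extension of $k$, there is an irreducible admissible supersingular representation at distance at most $3$ from every member of $\mathcal P$ in the extension graph.*

In particular, the category of locally admissible $\overline{\mathbb F}_p$-representations with a given central character is indecomposable.

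For the second theorem, let $L/\mathbb Q_p$ be a finite extension containing all conjugates of $F$, with integers $\mathcal O$, maximal ideal $\mathfrak m$ and residue field $k$. Let $Z$ be the centre of $G$ and put $K=\mathrm{GL}_2(\mathcal O_F)Z$. Fix a smooth character $\zeta:Z\to k^\times$ and a Serre weight with central character $\zeta$,
$$\sigma=\bigotimes_{j=0}^{\nu-1}(\mathrm{Sym}^{r_j})^{\mathrm{Fr}^j}\otimes{\det}^b,\qquad q=p^\nu,\quad 0\le r_j\le p-1. \tag{1}$$
Lift each embedding $\mathrm{Fr}^j:\mathbb F_q\to k$ to an embedding $F\to L$. Formula (1) then defines an algebraic representation $V$, with a lattice $V^\circ$ reducing to $\sigma$. Extend the action of $\mathrm{GL}_2(\mathcal O_F)$ on $V^\circ$ to $K$, so that $Z$ acts by a unitary lift $\tilde\zeta$ of $\zeta$. Let $\widetilde T$ be the integrally normalized Hecke operator (§7), and put
$$\mathsf B(V,a)=\big(\text{c-Ind}_K^GV^\circ/(\widetilde T-a)\big)[1/p].$$
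Over a quadratic extension of $L$, this is an unramified principal series tensored with $V$. For $F=\mathbb Q_p$ it is of the form considered in [P3].

**Theorem B.** *Let $\sigma$ be any Serre weight with central character $\zeta$, and let $a$ be any element of $\mathfrak m$.*

1. *Every irreducible smooth $k$-representation with central character $\zeta$ is a subquotient of the reduction of the universal unitary completion of $\mathsf B(V,a)$.*
2. *Let $\mathcal P$ be a finite set of irreducible admissible $k$-representations with central character $\zeta$. There are an indecomposable admissible unitary Banach representation $\Pi$, a $G$-map $\mathsf B(V,a)\to\Pi$ with dense image, and an open bounded invariant lattice $\Pi^\circ\subset\Pi$, such that*
$$\bigoplus_{\pi\in\mathcal P}\pi\hookrightarrow\Pi^\circ/\mathfrak m\Pi^\circ.$$

A non-split extension forces the central characters to agree. So part 1 extends [P3, Theorem 1.1] to every $F$, and shows that for $F\neq\mathbb Q_p$ only the central character matters. For $F\ne\mathbb Q_p$ the universal completion in part 1 is not admissible, and part 2 gives the admissible version. I do not claim that $\Pi$ is topologically irreducible.

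### Method

The group $G$ is an amalgam of two subgroups that are compact modulo $Z$. Representations can therefore be built by gluing injective representations of these two subgroups [P1, BP]. Varying the gluing is the idea behind the constructions in [BP, Le, LS, Hg].

Supersingular representations are not finitely presented [Sr, Wu], so they have new relations arbitrarily far out on the tree. We change the gluing at such a relation, so that it produces a prescribed vector while any given finite part of the action is unchanged. Repeating this makes a chosen subquotient irreducible (Theorem 5.1). The other main input is that a certain graph of Serre weights is strongly connected (Proposition 4.3).

## 2. Notation and quoted results

Let $\varpi$ be a uniformizer of $F$, and put
$$w=\begin{pmatrix}0&1\\ \varpi&0\end{pmatrix},\qquad t=\begin{pmatrix}\varpi&0\\0&1\end{pmatrix},\qquad u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}.$$
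Let $I$ be $Z$ times the upper Iwahori subgroup, let $I_1$ be the pro-$p$ Iwahori subgroup, and let $N=\langle I,w\rangle$. Then $G=K*_IN$. So an action of $G$ is a pair of actions of $K$ and $N$ that agree on $I$. Put $G_m=K$ for even $m$ and $G_m=N$ for odd $m$.

Let $B=DU$ be the upper Borel subgroup, with $D$ diagonal, and let $\bar B$ be the lower one. Put $U_n=u(\varpi^n\mathcal O_F)$. Let $H\subset D$ consist of the matrices with Teichmüller entries, and put $\alpha(\mathrm{diag}([x],[y]))=x/y$. For a character $\chi$ of $H$, write $\chi^w$ for its conjugate by $w$.

Unless stated otherwise, representations of groups containing $Z$ are smooth, over $k$, with a fixed central character $\zeta$. Ext groups are computed in these categories. Admissible representations are closed under subquotients and extensions, and a non-zero one contains an irreducible subrepresentation.

A *weight* is an irreducible representation $\sigma$ of $K$. It has the form (1), so $\dim\sigma\le q$. The character $\chi_\sigma$ of $H$ on the line $\sigma^{I_1}$ is its *highest weight*. If $Q$ is admissible, then $\mathrm{Ext}^1_K(\sigma,Q)$ is finite-dimensional.

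Put $C_\sigma=\text{c-Ind}_K^G\sigma$. We identify a $K$-map $f:\sigma\to A$ with the corresponding $G$-map $C_\sigma\to A$, and write $\langle f\rangle$ for the image of the latter. By [BL], $\mathrm{End}_G(C_\sigma)=k[T]$. The operator $T$ acts on $\mathrm{Hom}_K(\sigma,A)$ by
$$(Tf)(x)=\sum_{\gamma\in K/I}\gamma w\,f(\xi(\gamma^{-1}x)). \tag{2}$$
Here $\xi\in\mathrm{End}_k(\sigma)$ is the non-zero map, unique up to a scalar, with $\xi h=(w^{-1}hw)\xi$ for $h\in I$. We will use that
$$k[T]\text{ acts on }C_\sigma\text{ without torsion},\qquad TC_\sigma\cap(\sigma\oplus w\sigma)=0. \tag{3}$$
Indeed, for $0\ne x\in\sigma$ the function $Tx$ on the tree is non-zero at two or more neighbours of the base vertex. Otherwise its $K$-span would have dimension at least $q+1$. Hence $T$ increases by one the maximal distance of a support from the base edge, which gives (3).

We quote two theorems, stated over an algebraic closure $\bar k$.

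**Barthel–Livné [BL].** A principal series is either irreducible or a non-split extension of a twisted Steinberg representation by a character. For $\lambda\ne0$, the representation $C_\sigma/(T-\lambda)$ has finite length and the same constituents as a principal series. An irreducible admissible $\pi$ is either a constituent of a principal series or supersingular. The operator $T$ on $\mathrm{Hom}_K(\sigma,\pi)$ is bijective for all $\sigma$ in the first case, and nilpotent for all $\sigma$ in the second.

**Schraen–Wu [Sr; Wu, Theorem 1.1].** If $d\geq2$, an irreducible supersingular representation is not finitely presented.

Here *finitely presented* means a quotient of $\text{c-Ind}_K^GW$, with $\dim W<\infty$, by a finitely generated subrepresentation. Every surjection onto such a representation from a finitely generated one has finitely generated kernel [Hu, Proposition 4.4].

An irreducible admissible representation over $k$ becomes, over a finite extension, a direct sum of Galois conjugate absolutely irreducible ones. So the dichotomy for $T$ and the Schraen–Wu theorem also hold over $k$.

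Call an admissible representation *of principal type* if it has no supersingular irreducible subquotient. We have:

* **(P1)** If $A$ is of principal type, then $T$ is injective on $\mathrm{Hom}_K(\sigma,A)$. Indeed, if $f\neq0$ and $Tf=0$, any irreducible quotient of $\langle f\rangle$ is supersingular.
* **(P2)** If $A$ is admissible and has no non-zero subrepresentation of principal type, then $T$ is nilpotent on $\mathrm{Hom}_K(\sigma,A)$. Otherwise $A$ contains a non-zero quotient of $C_\sigma/P(T)$ for a polynomial $P$ with $P(0)\ne0$.

## 3. Two lemmas on the amalgam

For $\Gamma\in\{K,N,I\}$, let $C(\Gamma)=\mathrm{Ind}_Z^\Gamma\zeta$ be the smooth induction. It is admissible and injective, and $C(\Gamma)|_I\cong C(I)^{[\Gamma:I]}$. A *frame* is a representation $\Omega$ of $G$ such that $\Omega|_\Gamma$ is a finite direct sum of copies of $C(\Gamma)$ for both $\Gamma=K$ and $\Gamma=N$. The first lemma is a variant of [BP, §9].

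**Lemma 3.1.** *Let $W$ be an admissible representation of $K$. Let $W'\subset W$ be an $I$-stable subspace whose $I$-action is extended to $N$. Then there is a $K$-embedding of $W$ in a frame that is $N$-equivariant on $W'$. In particular, every admissible representation of $G$ embeds in a frame.*

*Proof.* For large $r$, embed $W$ in $C(K)^{2r}$ and $W'$ in $C(N)^{(q+1)r}$. Over $I$ the two targets are isomorphic, admissible and injective. Each is the direct sum of an injective envelope of $W'$ and an injective complement. The complements have isomorphic socles, so they are isomorphic. Hence there is an $I$-isomorphism between the targets that is the identity on $W'$. Use it to transport the action of $N$. ∎

Let $A$ be a representation of $G$ generated by a finite-dimensional $K$-stable subspace $A_0$. Put $A_{-1}=0$, and for $m\ge1$ let $A_m$ be the span of $G_mA_{m-1}$. We call this the *filtration generated by $A_0$*. There are natural surjections
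$$\beta_m:\mathrm{Ind}_I^{G_m}(A_{m-1}/A_{m-2})\to A_m/A_{m-2}.$$

**Lemma 3.2.**

1. *$A$ is finitely presented if and only if $\beta_m$ is bijective for all large $m$.*
2. *Suppose that $A$ is finitely presented and that $m$ is even and sufficiently large. Let $Y\subset A_m$ be an irreducible $K$-subrepresentation not contained in $A_{m-2}$. Then $Y\cap A_{m-1}=0$, and $\text{c-Ind}_K^GY\to A$ is injective.*

*Proof.* (1) Fix an even $n\ge2$, and put $A'_m=A_m$ for $m\le n$. For $m>n$, define $A'_m$ as the pushout of
$$A'_{m-2}\twoheadleftarrow\mathrm{Ind}_I^{G_m}A'_{m-2}\hookrightarrow\mathrm{Ind}_I^{G_m}A'_{m-1}.$$
It contains $A'_{m-2}$, with quotient $\mathrm{Ind}_I^{G_m}(A'_{m-1}/A'_{m-2})$. So it contains $A'_{m-1}$. The union $A^{(n)}$ of the $A'_m$ has compatible actions of $K$ and $N$, hence an action of $G$.

A $G$-map out of $A^{(n)}$ is the same as a $K$-map out of $A_n$ that is $N$-equivariant on $A_{n-1}$. Thus $A^{(n)}$ is finitely presented, and there are surjections $A^{(2)}\to A^{(4)}\to\cdots$ with colimit $A$. By induction on $m$, the map $A^{(n)}\to A$ is bijective exactly when $\beta_m$ is bijective for all $m>n$. This proves the "if" direction. Conversely, if $A$ is finitely presented, the kernel of $A^{(2)}\to A$ is finitely generated. It therefore dies in some $A^{(n)}$, and then $A^{(n)}=A$.

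(2) The weight $Y$ embeds in $A_m/A_{m-2}=\mathrm{Ind}_I^K(A_{m-1}/A_{m-2})$. If it met $A_{m-1}$, it would have dimension at least $q+1$. So $Y\cap A_{m-1}=0$.

Let $(Y_j)$ be the filtration of $\text{c-Ind}_K^GY$ generated by $Y$. The functor $\Phi_j(W)=(\mathrm{Ind}_I^{G_j}W)/W$ on $I$-representations is exact. For $j\ge1$ we have maps
$$\Phi_j(Y_{j-1}/Y_{j-2})\twoheadrightarrow Y_j/Y_{j-1}\to A_{m+j}/A_{m+j-1}=\Phi_j(A_{m+j-1}/A_{m+j-2}).$$
By induction on $j$, starting from $Y\cap A_{m-1}=0$, the composite is injective. Hence so is the second map. Thus $\text{c-Ind}_K^GY\to A$ is injective on graded pieces. ∎

## 4. The graph of weights

For a smooth representation $A$ of $B$, let $\varphi$ be the Hecke operator
$$H^i(U_0,A)\xrightarrow{\ t\ }H^i(U_1,A)\xrightarrow{\ \mathrm{cores}\ }H^i(U_0,A),$$
and put $h^i(A)=H^i(U_0,A)[\varphi^{-1}]$. This is a smooth representation of $D$, with $t$ acting by $\varphi$. The $h^i$ form a $\delta$-functor and commute with filtered colimits. The use of these modules goes back to Emerton [E2] and Schraen [Sr].

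The group $U_0\cong\mathbb Z_p^d$ is a Poincaré duality group of dimension $d$, so $h^i=0$ for $i>d$. A frame $\Omega$ is injective over $U_0$, so $h^i(\Omega)=0$ for $i>0$. The first assertion of the next lemma is standard (compare [Ha]).

**Lemma 4.1.**

1. *If $A$ is of principal type, then $h^i(A)=0$ for $0<i<d$.*
2. *$h^i(C_\sigma)=k[\varphi^{\pm1}]\otimes_kH^i(U_0,\sigma)$.*
3. *On $h^i(C_\sigma)$, the operator $T$ is nilpotent if $0<i<d$, and bijective if $i=d$.*

*Proof.* (1) Restriction from $U_0$ to $u(p\mathcal O_F)$ is zero on $H^j(U_0,k)=\bigwedge^j\mathrm{Hom}(U_0,k)$ for $j>0$. By duality, the corresponding corestriction is zero in degrees less than $d$. Corestriction is always bijective in degree $d$. So for a character of $B$, $h^i$ is zero for $i<d$ and one-dimensional for $i=d$.

Evaluation at $1$ maps a principal series $\mathrm{Ind}_B^G\chi$ onto $\chi$. The kernel is $C_c^\infty(U,k)$ as a $U$-representation, and this is $U_0$-acyclic. A twisted Steinberg representation is also $C_c^\infty(U,k)$ over $U$. This proves (1) for irreducible $A$, after extending scalars. In general, Zorn's lemma gives a maximal $A'\subset A$ with $h^i(A')=0$. Then $A/A'$ has no irreducible subrepresentation, so $A'=A$.

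The same computation shows that $h^d(C_\sigma/(T-\lambda))$ is one-dimensional for $\lambda\in\bar k^\times$.

(2) The span $C^+$ of the $U_0t^n\sigma$, $n\geq0$, is $\bigoplus_{n\ge0}\mathrm{Ind}_{U_n}^{U_0}t^n\sigma$. By Shapiro's lemma, $H^i(U_0,C^+)=k[\varphi]\otimes H^i(U_0,\sigma)$. By the Iwasawa decomposition, $t$ is locally nilpotent on $C_\sigma/C^+$. So $\varphi$ is locally nilpotent on the cohomology of this quotient, and (2) follows.

(3) We may take $k=\bar k$. Let $0<i<d$. By (1) and (3) of §2, $T-\lambda$ is surjective on $h^i(C_\sigma)$ for all $\lambda\ne0$, because $h^i(C_\sigma/(T-\lambda))=0$ by part 1. This module is finitely generated over $k[\varphi^{\pm1},T]$. By the Nullstellensatz, $T$ is nilpotent on it.

The module $h^d(C_\sigma)$ is free of rank one, so $T$ acts by a Laurent polynomial $\Theta(\varphi)$. The quotient $k[\varphi^{\pm1}]/(\Theta-\lambda)$ is one-dimensional for all $\lambda\neq0$. Taking $\lambda$ general gives $\Theta=c\varphi^{\pm1}+c'$ with $c\ne0$. If $c'\ne0$, then $\lambda=c'$ gives a contradiction. So $\Theta$ is a unit. ∎

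Draw an arrow $\sigma\to\sigma'$ between weights if $\mathrm{Hom}_K(\sigma',C_\sigma/T)$ is infinite-dimensional. For generic weights, explicit $I_1$-invariants of $C_\sigma/T$ were computed in [Sc, He]. We need a criterion valid for all weights.

**Lemma 4.2.** *If $\chi_{\sigma'}$ occurs in the $H$-representation $H^1(U_0,\sigma)$, then $\sigma\to\sigma'$.*

*Proof.* Put $\chi=\chi_{\sigma'}$. Choose $n$ with $T^n=0$ on $h^1(C_\sigma)$, and put $A=C_\sigma/T^n$. By dévissage it suffices to show that $\mathrm{Hom}_K(\sigma',A)$ is infinite-dimensional.

The connecting map $h^0(A)\to h^1(C_\sigma)$ is surjective. By Lemma 4.1(2), the $\chi$-eigenspace of $A^{U_0}$ contains an element $y$ that is not $k[\varphi]$-torsion.

We may take $y$ fixed by $D\cap I_1$. Indeed, this group acts through a finite $p$-group on the $k[\varphi][D\cap I_1]$-module generated by $y$. There are non-zero invariants after tensoring with $k(\varphi)$, and invariants commute with this localization.

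If $y$ is fixed by the lower unipotent matrices congruent to $1$ modulo $\varpi^m$, with $m\ge2$, then $\varphi y$ is fixed by those congruent to $1$ modulo $\varpi^{m-1}$. This follows from the Iwahori decomposition. So we may take $y\in A^{I_1}$.

Any $y'$ in the $\chi$-eigenspace of $A^{I_1}$ defines a $K$-map $\mathrm{Ind}_I^K\chi^w\to A$ with $1\otimes1\mapsto wy'$. This map sends
$$v=\sum_{x\in\mathbb F_q}\begin{pmatrix}[x]&1\\1&0\end{pmatrix}\otimes1$$
to $\varphi y'$. The weight $\sigma'$ embeds in $\mathrm{Ind}_I^K\chi^w$. Its highest weight vector is $v$ if $\dim\sigma'>1$, and is $v\pm1\otimes1$ if $\dim\sigma'=1$ [BP, §2].

So it suffices to show that $y'\mapsto\varphi y'$ and $y'\mapsto\varphi y'\pm wy'$ are injective on the infinite-dimensional space $\varphi k[\varphi]y$. The first is clear. For the second, a non-zero $y'$ in this space is the highest weight vector of an irreducible $K$-subrepresentation. Since $w^2$ is central, $\varphi wy'$ is an $I_1$-invariant vector in that subrepresentation, so it lies in $ky'$. Thus $\varphi y'=\mp wy'$ would give $\varphi^2y'\in ky'$. This is impossible, as $y'$ is not torsion. ∎

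**Proposition 4.3.** *For any weights $\sigma,\sigma'$ with central character $\zeta$, there is a directed path of positive length from $\sigma$ to $\sigma'$.*

*Proof.* The characters of $H$ that agree with $\zeta$ on $H\cap Z$ form one orbit under multiplication by $\alpha$, which has order $q-1$. Put $\chi=\chi_\sigma$. It suffices to show that $\sigma$ leads to every weight of highest weight $\chi\alpha^{-1}$ if $F$ is ramified, and to every weight of highest weight $\chi\alpha^{-p}$ if $F$ is unramified.

*Ramified case.* Since $p\in\varpi^2\mathcal O_F$, the map $u([x_0]+[x_1]\varpi+\cdots)\mapsto x_1$ is a homomorphism $U_0\to k$. Multiplying it by a highest weight vector gives a class in $H^1(U_0,\sigma)$ on which $H$ acts by $\chi\alpha^{-1}$. This class is non-zero on $U_1$, which acts trivially on $\sigma$. Apply Lemma 4.2.

*Unramified case.* Here $\nu=d\geq2$. The elements $Y_j=\sum_{x\in\mathbb F_q^\times}x^{-p^j}u([x])$ give a basis of the cotangent space $k\otimes_{\mathbb F_p}\mathbb F_q$ of $k[[U_0]]$. So $k[[U_0]]=k[[Y_0,\dots,Y_{\nu-1}]]$, and $H$ acts on $Y_j$ by $\alpha^{p^j}$. On the weight $\sigma$, the element $Y_j$ acts as minus the raising operator of the $j$-th tensor factor. Hence $\sigma\cong k[[U_0]]/(Y_j^{r_j+1})_j$.

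Thus, compatibly with $H$, we can identify $\sigma$ with the span of the monomials $\prod Y_j^{-i_j}$, $0\le i_j\le r_j$, in the injective module $J=\chi\otimes k[Y_0^{-1},\dots,Y_{\nu-1}^{-1}]$. The group $H^1(U_0,\sigma)=(J/\sigma)^{U_0}$ contains $Y_j^{-r_j-1}$. By Lemma 4.2, for each $j$ there is an arrow from $\sigma$ to every weight of highest weight
$$\chi\alpha^{-(r_j+1)p^j}.$$

If $r_1=0$, take $j=1$. If $r_0=p-1$, take $j=0$. In the remaining case, $j=0$ leads to the weight with digits $(p-2-r_0,\,r_1-1,\,r_2,\dots)$ and highest weight $\chi\alpha^{-r_0-1}$. A second arrow with $j=0$ multiplies the highest weight by $\alpha^{-(p-1-r_0)}$. In each case we reach every weight of highest weight $\chi\alpha^{-p}$. ∎

**Corollary 4.4.** *For any weight $\sigma$, every irreducible smooth representation with central character $\zeta$ is a subquotient of $C_\sigma/T$.*

*Proof.* By Lemma 3.2(2), an arrow $\sigma\to\sigma'$ gives an embedding $C_{\sigma'}\hookrightarrow C_\sigma/T$. By Proposition 4.3, every $C_{\sigma'}$ is therefore a subquotient of $C_\sigma/T$. Every irreducible representation is a quotient of some $C_{\sigma'}$. ∎

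## 5. The gluing theorem

**Theorem 5.1.** *Let $Q$ be an admissible representation of $G$. Let $(\sigma_i,s_i,n_i)$ be a non-empty finite list, where $\sigma_i$ is a weight, $s_i\in\mathrm{Hom}_K(\sigma_i,Q)$ may be zero, and $n_i\ge1$. There are admissible representations $Q\subset M\subset\Omega$ and maps $f_i\in\mathrm{Hom}_K(\sigma_i,\Omega)$ with the following properties.*

* *(a) $T^{n_i}f_i=s_i$, and all the $f_i$ generate the same subrepresentation $X$.*
* *(b) $f_i$ is injective on $\sigma_i\oplus w\sigma_i\subset C_{\sigma_i}$, and $T^{n_i-1}f_i$ is non-zero modulo $M$.*
* *(c) $M/Q$ is of principal type.*
* *(d) $\tau=(X+M)/M$ is irreducible and supersingular, and lies in every non-zero subrepresentation of $\Omega/M$.*

*If $k$ is finite, $\Omega$ can be taken to be a frame.*

*Proof.* We may lengthen the list. So we assume that it contains $(\sigma,0,1)$ for every weight $\sigma$, and we write $f_\sigma$ for the corresponding map. By Proposition 4.3 we may also assume that it is indexed by a finite cyclic group, with $\sigma_i\to\sigma_{i+1}$ for all $i$.

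**Step 1: a frame satisfying (a), (b) and (c).** Let $X^\sharp$ be the quotient of $Q\oplus\bigoplus_iC_{\sigma_i}$ by the relations $T^{n_i}y=s_i(y)$ for $y\in C_{\sigma_i}$. By (3), there is an exact sequence
$$0\to Q\to X^\sharp\to\bigoplus_iA_i\to0,\qquad A_i=C_{\sigma_i}/T^{n_i}.$$
Let $f_i^\sharp:\sigma_i\to X^\sharp$ be the natural map. Let $(W_{i,m})_m$ be the filtration generated by $f_i^\sharp(\sigma_i)$, and let $A_{i,m}$ be the image of $W_{i,m}$ in $A_i$.

The kernel of $\langle f_i^\sharp\rangle\to A_i$ is $\langle s_i\rangle$, which is admissible. So a subspace of finite codimension in $\mathrm{Hom}_K(\sigma_{i+1},A_i)$ lifts to $\langle f_i^\sharp\rangle$. This Hom space is infinite-dimensional, because $A_i$ contains $C_{\sigma_i}/T$. By Lemma 3.2(2), we can choose an even $m_i\ge2n_i$ and a $K$-map
$$j_i:\sigma_{i+1}\to W_{i,m_i}+\langle s_i\rangle$$
that induces an injection $\sigma_{i+1}\to A_{i,m_i}/A_{i,m_i-1}$. Put
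$$W=Q+\sum_iW_{i,m_i},\qquad W'=Q+\sum_iW_{i,m_i-1},\qquad Y=\sum_i(j_i-f_{i+1}^\sharp)(\sigma_{i+1}).$$
Then $W$ and $Y$ are $K$-stable, and $W'$ is $N$-stable. Projecting to $W/W'=\bigoplus_iA_{i,m_i}/A_{i,m_i-1}$ shows that $Y\cap W'=0$.

Apply Lemma 3.1 to $W'\subset W/Y$. We get a frame $\Omega$ and a $K$-map $\iota:W\to\Omega$ with kernel $Y$, which is injective and $N$-equivariant on $W'$. In particular, $\iota$ embeds $Q$ as a $G$-subrepresentation.

Put $f_i=\iota f_i^\sharp$. Then $\iota(W_{i,m_i})\subset\langle f_i\rangle$. By (2) and $m_i\ge2n_i$, we have $T^rf_i=\iota T^rf_i^\sharp$ for $r\le n_i$. Hence $T^{n_i}f_i=s_i$, and so $\langle s_i\rangle\subset\langle f_i\rangle$. Since $f_{i+1}=\iota j_i$, it follows that $\langle f_{i+1}\rangle\subset\langle f_i\rangle$. Going around the cycle proves (a).

By (3) and the injectivity of $\iota$ on $W'$, the map $f_i$ is injective on $\sigma_i\oplus w\sigma_i$, and $T^{n_i-1}f_i$ is non-zero modulo $Q$. Let $M/Q$ be the largest subrepresentation of $\Omega/Q$ of principal type. Then (c) holds. Modulo $Q$, the map $T^{n_i-1}f_i$ is killed by $T$, so (P1) gives (b). By (P2),
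$$T\text{ is nilpotent on }\mathrm{Hom}_K(\sigma,\Omega/M)\text{ for every }\sigma. \tag{4}$$

**Step 2: modifications.** Let $S\subset\Omega$ be finite. An *$S$-modification* of an action of $G$ on the vector space $\Omega$ is a second action $*$ such that:

* the two actions of $I$ coincide;
* $\gamma*y=\gamma y$ for all $\gamma\in K\cup N$ and $y\in M\cup S$.

A modification is again smooth and admissible, and induces the same action on $M$. Every element of $G$ is a word in $K\cup N$. So any finite number of values $gy$ are unchanged by all $S$-modifications, once $S$ is large enough. Hence there is a finite set $S_0$ such that every $S_0$-modification preserves the $K$-linearity of the $f_i$ and properties (a), (b) and (c).

The space $(\Omega/M)^{I_1}$ is finite-dimensional and is unchanged by modifications. Its $K$-span $\Sigma$ contains every weight of $\Omega/M$. Enlarge $S_0$ to contain lifts of a basis of $\Sigma+w\Sigma$. Then $S_0$-modifications change neither the spaces $\mathrm{Hom}_K(\sigma,\Omega/M)$ nor, by (2), the action of $T$ on them. In particular they preserve (4).

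**Step 3: changing one relation.** We prove the following claim.

> Give $\Omega$ an $S_0$-modification of the original action that is a frame. Let $S\supset S_0$ be finite, and let $g$ be a non-zero $K$-map from a weight to $\Omega/M$. Then this action has an $S$-modification, again a frame, for which $\langle g\rangle$ contains the image of some $f_\sigma$ in $\Omega/M$.

Choose an irreducible subrepresentation $P\subset\langle g\rangle$ and a weight $P_0\subset P$. Enlarge $S$ so that $P_0\subset\langle g\rangle$ remains true after any $S$-modification. Choose a finite-dimensional $I$-stable subspace $S'\subset\Omega$ containing $KS$, $NS$, $\Omega^{I_1}$ and all the spaces $f_\sigma(\sigma)+wf_\sigma(\sigma)$.

Let $(P_m)$ be the filtration of $P$ generated by $P_0$, and let $\widetilde P_m$ be the preimage of $P_m$ in $\Omega$. For all large $m$,
$$S'\cap\widetilde P_{m-1}\subset\widetilde P_{m-2}. \tag{5}$$
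By (4), $P$ is supersingular, so it is not finitely presented. By Lemma 3.2(1), we can choose $m\ge2$ satisfying (5) and an irreducible $G_m$-subrepresentation
$$\rho\subset\ker\big(\mathrm{Ind}_I^{G_m}(P_{m-1}/P_{m-2})\to P_m/P_{m-2}\big).$$

We next choose a weight $\sigma$ and a $G_m$-map $\psi:\rho\to f_\sigma(\sigma)+wf_\sigma(\sigma)$ whose image generates $\langle f_\sigma\rangle$, also after any $S$-modification. For this we may assume that $S$ contains a basis of each $f_\sigma(\sigma)$.

* If $G_m=K$, take $\sigma=\rho$ and $\psi=f_\sigma$.
* If $G_m=N$, embed $\rho$ in $\mathrm{Ind}_I^N\chi$ for a character $\chi$. Take $\sigma$ of highest weight $\chi$, and one-dimensional if $\chi=\chi^w$. Let $v$ span $f_\sigma(\sigma)^{I_1}$. By (b), $\mathrm{Ind}_I^N\chi\cong kv\oplus kwv$, which defines $\psi$. The image is $w$-stable, so it contains a vector $v+cwv$. If $\chi\neq\chi^w$, projecting to the $\chi$-eigenspace gives $v$. If $\chi=\chi^w$, then $Tf_\sigma=0$ and (2) give
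$$\sum_{\gamma\in K/I}\sigma(\gamma)^{-1}\gamma(v+cwv)=(q+1)v=v.$$

Since $\Omega$ is injective over $G_m$, the map $\psi$ extends to a $G_m$-map
$$\psi:\mathrm{Ind}_I^{G_m}(P_{m-1}/P_{m-2})\to\Omega.$$
Let $\psi_0:\widetilde P_{m-1}/\widetilde P_{m-2}\to\Omega$ be the corresponding $I$-map. By (5) and injectivity over $I$, there is an $\varepsilon\in\mathrm{End}_I(\Omega)$ that induces $\psi_0$ and vanishes on $\widetilde P_{m-2}+S'$.

Put $\theta=1+\varepsilon$. It is the identity on $\Omega^{I_1}$, so it is injective. It preserves the finite-dimensional spaces of invariants of open subgroups of $I_1$, so it is bijective. Keep the action of $G_{m-1}$, and define
$$\gamma*y=\theta^{-1}\gamma\theta y\qquad(\gamma\in G_m).$$
This is a frame and an $S$-modification.

The action of $G_m$ on $\widetilde P_{m-2}$ is unchanged. So the new $\langle g\rangle$ still contains $P_0,P_1,\dots,P_{m-1}$. Write $r\in\rho$ as $\sum_l\gamma_l\otimes y_l$, with $\gamma_l\in G_m$ and $y_l\in\widetilde P_{m-1}$. By the choice of $\rho$, the vector $z=\sum_l\gamma_ly_l$ lies in $\widetilde P_{m-2}$. Since $\theta$ fixes $z$ and $\psi(r)$,
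$$\sum_l\gamma_l*y_l=\theta^{-1}\Big(z+\sum_l\gamma_l\psi_0(y_l)\Big)=\theta^{-1}\big(z+\psi(r)\big)=z+\psi(r).$$
Thus the new $\langle g\rangle$ contains $\psi(\rho)$ modulo $M$. This proves the claim.

**Step 4: conclusion.** The field $k$ is countable. So $\Omega$ is countable, and the non-zero $K$-maps from weights to $\Omega/M$ can be listed as $g_1,g_2,\dots$. Apply the claim to each of them in turn. After the $r$-th application, enlarge $S$ so that the conclusion for $g_r$ survives all further $S$-modifications, and so that $S$ contains the first $r$ elements of $\Omega$.

If $k$ is finite, the process stops and we obtain a frame. Otherwise, for each $y\in\Omega$, the values $\gamma y$ with $\gamma\in K\cup N$ eventually stabilize. The limits define actions of $K$ and $N$ that agree on $I$. The resulting action of $G$ is an $S$-modification of the action at each stage, for the set $S$ of that stage.

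In both cases (a), (b), (c) and (4) hold for the final action. Every non-zero subrepresentation of $\Omega/M$ contains the image of some $g_r$. It therefore contains the image of some $f_\sigma$, and hence $\tau$. By (b), $\tau\ne0$. So $\tau$ is irreducible, and by (4) it is supersingular. ∎

## 6. Proof of Theorem A

Let $\chi:D\to k^\times$ be a smooth character with $\chi|_Z=\zeta$. Put $D'=ZHt^{\mathbb Z}$, so that $D=D'(D\cap I_1)$. Let $h^i_\chi$ be the localization of $h^i$ at the kernel of $\chi:k[D']\to k$. The $h^i_\chi$ again form a $\delta$-functor.

We use the following facts about ordinary parts. For admissible $A$, the representation $h^0(A)$ is Emerton's $\mathrm{Ord}_B(A)$, and it is a union of finite-dimensional $D$-subrepresentations. For finite-dimensional $R$ there is a natural isomorphism
$$\mathrm{Hom}_G(\mathrm{Ind}_{\bar B}^GR,A)\cong\mathrm{Hom}_D(R,h^0(A)). \tag{6}$$
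See [E2, I, Theorem 4.4.6, and II, §3], and [Vi] for general coefficient fields.

**Lemma 6.1.** *If $\tau$ is admissible and $h^1_\chi(\tau)\ne0$, then $\mathrm{Ext}^1_G(\mathrm{Ind}_{\bar B}^G\chi,\tau)\neq0$.*

*Proof.* Embed $\tau$ in a frame $\Omega$. Since $h^1(\Omega)=0$, the map $h^0_\chi(\Omega)\to h^0_\chi(\Omega/\tau)$ is not surjective. So there is a finite-dimensional $D$-subrepresentation $R\subset h^0(\Omega/\tau)$, not contained in the image of $h^0(\Omega)$, whose constituents over $D'$ all equal $\chi$. As $D\cap I_1$ is pro-$p$, its constituents over $D$ also equal $\chi$.

By (6), the corresponding map $\mathrm{Ind}_{\bar B}^GR\to\Omega/\tau$ does not lift to $\Omega$. Hence $\mathrm{Ext}^1_G(\mathrm{Ind}_{\bar B}^GR,\tau)\neq0$. Dévissage in $R$ finishes the proof. ∎

**Lemma 6.2.** *There are an admissible representation $Q_\chi$, a weight $\sigma$ and a $K$-map $s:\sigma\to Q_\chi$ such that $s_*:H^2(U_0,\sigma)\to h^2_\chi(Q_\chi)$ is non-zero.*

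*Proof.* We first choose $\sigma$. Since $d\geq2$, we have $H^2(U_0,k)\ne0$. So there is a character $\eta$ of $I$ such that $\chi|_H$ occurs in $H^2(U_0,\eta)$. Over $I$, the character $\eta$ is a direct summand of $\mathrm{Ind}_I^K\eta$. Hence $\chi|_H$ occurs in $H^2(U_0,\sigma)$ for some constituent $\sigma$ of $\mathrm{Ind}_I^K\eta$.

Let $\delta$ be the character of $D$ on the line $h^d(k)$. It is trivial on $Z$. Put $\chi'=\chi\delta^{-1}$ and $Q^0=\mathrm{Ind}_{D'U}^G\chi'$. Then $Q^0|_K=\mathrm{Ind}_{ZHU_0}^K\chi'$, so $Q^0$ is admissible. Using Lemma 3.1, choose exact sequences
$$0\to Q^j\to\Omega^j\to Q^{j+1}\to0$$
with each $\Omega^j$ a frame, and put $Q_\chi=Q^{d-2}$. The connecting maps and evaluation at $1$ give
$$\ell:H^2(U_0,Q_\chi)\to H^d(U_0,Q^0)\to H^d(U_0,\chi').$$
This map commutes with $ZH$ and $\varphi$, which act on the target through $\chi$. So $\ell$ factors through $h^2_\chi(Q_\chi)$.

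Dimension shifting and Shapiro's lemma give a surjection $s\mapsto e_s$,
$$\mathrm{Hom}_K(\sigma,Q_\chi)\twoheadrightarrow\mathrm{Ext}^{d-2}_K(\sigma,Q^0)=H^{d-2}(U_0,\sigma^*\otimes\chi')^H.$$
Up to sign, $\ell\circ s_*$ is cup product with $e_s$. The Poincaré pairing
$$H^2(U_0,\sigma)\times H^{d-2}(U_0,\sigma^*\otimes\chi')\to H^d(U_0,\chi')$$
is perfect and $H$-equivariant. It therefore pairs the non-zero $\chi$-eigenspace of the first factor perfectly with the $H$-invariants of the second. So $\ell\circ s_*\ne0$ for some $s$. ∎

Call a supersingular irreducible admissible $\pi$ *isolated* if $\mathrm{Ext}^1_G(\rho,\pi)=0$ for every non-supersingular irreducible admissible $\rho$.

**Theorem 6.3.** *Let $\mathcal S$ be a finite set of isolated representations, and let $\mathcal X$ be a finite set of smooth characters of $D$ extending $\zeta$. There is an irreducible admissible supersingular $\tau$ with*
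$$\mathrm{Ext}^1_G(\tau,\pi)\ne0\quad(\pi\in\mathcal S),\qquad \mathrm{Ext}^1_G(\mathrm{Ind}_{\bar B}^G\chi,\tau)\ne0\quad(\chi\in\mathcal X).$$

*Proof.* Put $Q=\bigoplus_{\mathcal S}\pi\oplus\bigoplus_{\mathcal X}Q_\chi$. Choose $n\geq1$ such that $T^n$ kills every $\mathrm{Hom}_K(\sigma,\pi)$ with $\pi\in\mathcal S$. If $d\ge3$, require also that $T^n$ kills every $h^2(C_\sigma)$, as Lemma 4.1(3) allows. Apply Theorem 5.1 to a list consisting of:

* a triple $(\sigma,s,n)$ with $0\neq s:\sigma\to\pi$, for each $\pi\in\mathcal S$;
* a triple $(\sigma,s,n)$ with $s$ as in Lemma 6.2, for each $\chi\in\mathcal X$;
* one triple $(\sigma_0,0,1)$.

We obtain an exact sequence $0\to M\to X+M\to\tau\to0$.

Let $\pi\in\mathcal S$, with corresponding map $s=T^nf$. The projection $Q\to\pi$ extends to $M$. Indeed, take a maximal extension, defined on $M'\subset M$. If $M'\neq M$, then $M/M'$ contains a non-supersingular irreducible subrepresentation. As $\pi$ is isolated, the map extends further, a contradiction.

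If $\mathrm{Ext}^1_G(\tau,\pi)$ were zero, the projection would extend to a map $\mathrm{pr}:X+M\to\pi$. Then $s=\mathrm{pr}\circ s=T^n(\mathrm{pr}\circ f)=0$, which is false.

Now let $\chi\in\mathcal X$, with corresponding map $s=T^nf$. Choose $c\in H^2(U_0,\sigma)$ with $s_*c\neq0$ in $h^2_\chi(Q)$. By Lemma 4.1(1), $h^1(M/Q)=0$. So $s_*c$ is non-zero in $h^2_\chi(M)$.

On the other hand, $s_*c=0$ in $h^2(X)$. If $d\geq3$, this holds because $s=f\circ T^n$ on $C_\sigma$. If $d=2$, then $h^2$ is right exact and $X$ is a quotient of $C_{\sigma_0}/T$, so $h^2(X)=0$ by Lemma 4.1(3).

Thus $h^2_\chi(M)\to h^2_\chi(X+M)$ is not injective, and so $h^1_\chi(\tau)\neq0$. Apply Lemma 6.1. ∎

*Proof of Theorem A.* After a finite extension of $k$, each $\pi\in\mathcal P$ is of one of three kinds:

1. it is isolated;
2. it is a constituent of some $\mathrm{Ind}_{\bar B}^G\chi$, with $\chi$ valued in $k$;
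3. it is adjacent to such a constituent.

Apply Theorem 6.3 to the isolated members and to these characters $\chi$. Then $\tau$ is adjacent to each isolated member, and to some constituent of each $\mathrm{Ind}_{\bar B}^G\chi$. The two constituents of a reducible principal series are adjacent. So the distance from $\tau$ to $\pi$ is at most $1$, $2$ and $3$ in the three cases.

A path over a finite extension $k'$ gives a path over $k$. Indeed, an irreducible admissible $k'$-representation is, over $k$, a finite direct sum of copies of one irreducible representation. A non-split extension stays non-split over $k$, because $k'/k$ is separable. So $\mathcal P$ lies in one block over the original field.

Conversely, the annihilator in $k[Z]$ of an irreducible admissible representation is a maximal ideal. An extension between two such representations with different annihilators splits. So the annihilator is constant on a block. ∎

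## 7. Proof of Theorem B

Let $\tilde\xi$ be a scalar multiple of the algebraic action of $w^{-1}$ on $V$, chosen so that it preserves $V^\circ$ and is non-zero modulo $\mathfrak m$. It satisfies $\tilde\xi h=(w^{-1}hw)\tilde\xi$ for $h\in I$. By the uniqueness of $\xi$, we can rescale it by a unit so that it reduces to $\xi$. Formula (2), with $\tilde\xi$ in place of $\xi$, defines $\widetilde T$. It reduces to $T$.

**Part 1.** By (3), $\text{c-Ind}_K^GV^\circ/(\widetilde T-a)$ is $\mathcal O$-torsion-free. It is a finitely generated $\mathcal O[G]$-module with reduction $C_\sigma/T$. Its $\mathfrak m$-adic completion is a unit ball of the universal unitary completion of $\mathsf B(V,a)$ [E1, Proposition 1.17]. Apply Corollary 4.4.

**Part 2.** Put $Q=\bigoplus_{\mathcal P}\pi$, and let $Q'$ be the sum of its supersingular summands. Choose $n\ge1$ such that $T^n$ kills every $\mathrm{Hom}_K(\sigma',Q')$. Apply Theorem 5.1 to the list consisting of:

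* the triples $(\sigma',s,n)$, where $\sigma'$ runs over all weights and $s$ over a basis of $\mathrm{Hom}_K(\sigma',Q)$;
* the triple $(\sigma,0,1)$, whose map we call $f$;
* the triple $(\sigma,0,n+1)$.

Since $k$ is finite, we can take $\Omega$ to be a frame. By the last triple and (b), $T^n\ne0$ on $\mathrm{Hom}_K(\sigma,\tau)$. So $\tau$ is not a summand of $Q$, and hence is not a subquotient of $M$.

*Every subrepresentation $X'\subset\Omega$ not contained in $M$ contains $Q$.* Write bars for images in $\Omega/X'$. By (d), $\bar X\subset\bar M$. The quotient $\bar M/\bar Q'$ is of principal type, while $X=\langle f\rangle$ and $Tf=0$. So $\bar X\subset\bar Q'$ by (P1). As $Q'$ is semisimple, $T^n$ kills every $\mathrm{Hom}_K(\sigma',\bar X)$. Therefore each $s$ in the list maps to zero in $\Omega/X'$. These maps generate $Q$, so $Q\subset X'$.

*Lifting $\Omega$.* We follow [P2, P3], but prescribe the Hecke eigenvalue. For $\Gamma\in\{K,N,I\}$, let $\mathcal C(\Gamma)$ be the module of continuous $\mathcal O$-valued functions on $\Gamma$ that transform under $Z$ by $\tilde\zeta$. Its reduction is $C(\Gamma)$, and $\mathcal C(\Gamma)|_I\cong\mathcal C(I)^{[\Gamma:I]}$.

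Let $\Lambda$ be a complete torsion-free $\mathcal O$-module with a continuous $\Gamma$-action and central character $\tilde\zeta$. Then
$$\mathrm{Hom}_\Gamma(\Lambda,\mathcal C(\Gamma))=\mathrm{Hom}_{\mathcal O}(\Lambda,\mathcal O).$$
So equivariant maps $\Lambda/\mathfrak m\to C(\Gamma)$ lift to $\mathcal C(\Gamma)$. Also, equivariant maps to $\mathcal C(\Gamma)$ extend along $\mathcal O$-split equivariant injections.

Let $E_K$ and $E_N$ be the finite sums of copies of $\mathcal C(K)$ and $\mathcal C(N)$ that lift $\Omega|_K$ and $\Omega|_N$. Lift the identity of $\Omega$ to an $I$-map $\theta:E_N\to E_K$. Every such lift is an isomorphism. Taking spans in $\text{c-Ind}_K^GV^\circ$, put
$$\Lambda_1=V^\circ\oplus wV^\circ,\qquad\Lambda_2=(V^\circ+\mathcal O[K]wV^\circ)/(\widetilde T-a)V^\circ.$$
Both are finite free $\mathcal O$-modules, the second by (3). There is a natural $I$-map $\iota:\Lambda_1\to\Lambda_2$.

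Since $Tf=0$, the map $f$ induces compatible maps from $\Lambda_1/\mathfrak m$ and $\Lambda_2/\mathfrak m$ to $\Omega$. Lift them to an $N$-map $v_1:\Lambda_1\to E_N$ and a $K$-map $v_2:\Lambda_2\to E_K$. By (b), $v_1$ is injective modulo $\mathfrak m$, so it is $\mathcal O$-split.

The $I$-map $v_2\iota-\theta v_1$ takes values in $\mathfrak mE_K$. Extend it along $v_1$ to an $I$-map $E_N\to\mathfrak mE_K$, and add this to $\theta$. We then have $\theta v_1=v_2\iota$.

Transport the action of $N$ to $E_K$ by $\theta$. This makes $E=E_K[1/p]$ a unitary Banach representation of $G$. Its unit ball $E^\circ=E_K$ reduces to $\Omega$, so $E$ is admissible. The map $v_2$ is $K$-equivariant and $v_2\iota$ is $N$-equivariant. By (2), the lift $\tilde f=v_2|_{V^\circ}$ of $f$ satisfies $\widetilde T\tilde f=a\tilde f$. It therefore defines a $G$-map $\mathsf B(V,a)\to E$.

*Choosing $\Pi$.* Let $\Pi_0$ be the closure of the image of this map. It is admissible. The reduction of $\Pi_0\cap E^\circ$ is a subrepresentation of $\Omega$ containing $\langle f\rangle=X$, so it has $\tau$ as a subquotient.

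The dual of $\Pi_0$ is a noetherian module over the Iwasawa algebra. Hence $\Pi_0$ is a finite direct sum of indecomposable closed subrepresentations $\Pi_1,\dots,\Pi_r$. The lattices $\Pi_0\cap E^\circ$ and $\bigoplus_{j\geq1}(\Pi_j\cap E^\circ)$ are commensurable, so their reductions have the same irreducible subquotients.

Thus for one summand $\Pi=\Pi_j$, the reduction of $\Pi^\circ=\Pi\cap E^\circ$ has $\tau$ as a subquotient. This reduction is then a subrepresentation of $\Omega$ not contained in $M$, so it contains $Q$. Finally, the composite $\mathsf B(V,a)\to\Pi_0\to\Pi$ has dense image. ∎
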